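# The three-halves law for stick knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** A knot made of $n$ straight sticks can have crossing number of order $n^2$. We prove that its arc index, braid index and hyperbolic volume are nevertheless at most $n^{3/2+o(1)}$. The exponent $3/2$ is optimal: it is attained by knots for the arc and braid indices, and by links for the volume. It follows that every alternating knot with $c$ crossings needs at least $c^{2/3-o(1)}$ sticks. The previous bound, going back to Negami in 1991, was of order $c^{1/2}$, even for $(2,q)$-torus knots. We also prove the conjecture of Adams et al. that the braid index is at most quadratic in the spiral index, and show that the quadratic order is attained.

## 1. Introduction

For a link $L$ we use the following notation.

- $s(L)$ is the stick number, the least number of edges in a polygonal representative.
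- $c(L)$ is the crossing number and $\beta(L)$ is the braid index.
- $\alpha(L)$ is the arc index. This is the least number of arcs in a presentation of $L$ as a union of arcs lying in distinct half-planes with a common boundary line. Equivalently, it is the least size of a grid diagram. For every orientation, $\beta(L)\le\alpha(L)/2$ [Cr].
- $t(L)$ is the least number of tetrahedra in a triangulation of the exterior. If $L$ is hyperbolic, then $\operatorname{vol}(L)\le v_3\,t(L)$, where $v_3$ is the volume of the regular ideal tetrahedron [Thu, Ch. 6].

### What was known

Adams, George, Hudson, Morrison, Starkston, Taylor and Turanova [A+] introduced the spiral index and the projective superbridge index. One of their main aims was to bound stick numbers from below. To my knowledge, two general methods for doing this have been available.

The first counts local maxima, through the bridge, superbridge or projective superbridge index. These invariants are bounded in terms of the bridge index. So for two-bridge knots, for example, they give only a constant.

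The second counts crossings. Negami [Ne] showed that $c(K)=O(s(K)^2)$, and Calvo [Ca] sharpened this, for nontrivial knots, to
$$s(K)\ge \tfrac12\bigl(7+\sqrt{8c(K)+1}\bigr).$$
The invariants $\alpha$, $\beta$, $t$ and $\operatorname{vol}$ are at most linear in $c$ (see [BP, FKP]), so they are $O(n^2)$ for an $n$-stick knot. I know of no earlier subquadratic bound for any of them.

In particular, the best lower bound for the torus knot $T(2,q)$ had order $\sqrt q$. The best upper bound is $\lfloor 2(q+1)/3\rfloor+4$ [JMT]; see [CRSS, Kl] for the recent status. Kolpakov and Rivin [KR] showed that there are $n^{\Theta(n)}$ knot types with at most $n$ sticks. This gives nearly linear lower bounds for most members of an exponentially large family, but not for any specified knot.

### Results

**Theorem A.** There is an absolute constant $C$ such that every link $L$ with $s(L)=n$ satisfies
$$\alpha(L),\ \beta(L),\ t(L)\ \le\ n^{3/2}e^{C\sqrt{\log n}}.$$
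If $L$ is hyperbolic, the same bound holds for $\operatorname{vol}(L)$.

**Theorem B.** There is $c_0>0$ such that for all sufficiently large $n$:

1. some knot $K$ with $s(K)\le n$ has $\alpha(K)\ge 2\beta(K)\ge c_0n^{3/2}$;
2. some hyperbolic link $L$ with $s(L)\le n$ has $v_3t(L)\ge\operatorname{vol}(L)\ge c_0n^{3/2}$.

Thus the maximum of each of the four invariants over $n$-stick links is $n^{3/2+o(1)}$.

**Corollary C.** Every alternating knot $K$ with crossing number $c\ge 3$ satisfies
$$s(K)\ \ge\ c^{2/3}e^{-C\sqrt{\log c}}.$$
For nontrivial torus knots $T(p,q)$ with $p,q>0$, the same bound holds with $p+q$ in place of $c$.

*Proof.* The arc index is at least two more than the spread of the Kauffman polynomial in its framing variable [MB]. For an alternating knot this spread is at least $c$ [Thi]. Also $\alpha(T(p,q))=p+q$ [EH, Ma]. Finally, suppose $m\le\alpha(K)$ and put $n=s(K)$. Either $n\ge m$, or Theorem A gives $m\le n^{3/2}e^{C\sqrt{\log m}}$. In both cases $n\ge m^{2/3}e^{-C\sqrt{\log m}}$. ∎

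The *spiral index* $sp(K)$ is the least number of maxima in a diagram of $K$ whose planar curvature never changes sign. It is conjectured in [A+, §2] that $\beta$ is bounded by a quadratic function of $sp$.

**Theorem D.** Every knot satisfies $\beta(K)\le 2\,sp(K)^2-sp(K)$. For each $m\ge3$ there is an alternating knot with $sp(K)=O(m)$ and $\beta(K)\ge m(m-2)$.

I do not know whether the factor $e^{C\sqrt{\log n}}$ can be removed. Nor do I determine the growth of $s(T(2,q))$, which may be linear. By Theorem B, no general inequality between $s$ and $\alpha$ can give an exponent better than $2/3$.

### Method

Aronov and Sharir [AS] used Guth's polynomial partitioning theorem to cut $n$ lines into $n^{3/2+o(1)}$ pieces that admit a depth order. We follow their recursive scheme. A depth order does not by itself give a small arc presentation, because reconnecting two pieces may require weaving among many others. We therefore build an order in which the total amount of weaving is also $n^{3/2+o(1)}$. The way we control weaving is in the spirit of spanning paths of low stabbing number [CW].

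The examples in Theorem B are cubic arrays of rods, as in the classical lower bound for depth cycles [C+]. We bound the braid index of our examples from below by an explicit Legendrian ruling.

Sections 2–4 prove Theorems A and B(2). Section 5 proves Theorem B(1), and Section 6 proves Theorem D.

## 2. Layerings and arc presentations

Let $P\subset\mathbb R^3$ be a polygonal link with $n$ edges, and let $\pi(x,y,z)=(x,y)$. Say that $P$ is *in general position* if its vertices have distinct $x$-coordinates and $\pi|_P$ is a regular projection with no vertex over a double point. The points of $P$ over double points are the *crossing points*.

Shorten each edge slightly at both ends. Do this so that the removed ends contain no crossing point, and ends removed at different vertices have disjoint $x$-ranges. This leaves a set $S_0$ of $n$ pairwise disjoint closed segments.

Let $\Lambda=(\sigma_1,\dots,\sigma_M)$ be a list of nondegenerate closed subsegments of edges, and let $q=(x_0,y_0)$. The *word* of $\Lambda$ at $q$ is formed by reading through the list and writing:

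- $+$ if $\sigma_i$ has a point with $x=x_0$ and $y>y_0$;
- $-$ if $\sigma_i$ has a point with $x=x_0$ and $y<y_0$;
- nothing otherwise.

Let $r(\Lambda,q)$ be the number of *runs*, that is, maximal constant subwords. The number of runs is subadditive under concatenation. It does not increase when letters are deleted or repeated in place.

**Definition.** A *layering* of $S\subseteq S_0$ is obtained as follows. Cut the segments of $S$ at finitely many interior points, none of which is a crossing point of $P$. List the resulting closed pieces as $\Lambda=(\sigma_1,\dots,\sigma_M)$ so that $i<j$ whenever a point of $\sigma_i$ lies vertically below a point of $\sigma_j$.

The *width* of the layering is $r(\Lambda)=\max_q r(\Lambda,q)$. If a cut $p$ is the common endpoint of $\sigma_i$ and $\sigma_j$, with $i<j$, its *cost* is
$$1+r\bigl((\sigma_i,\sigma_{i+1},\dots,\sigma_j),\pi(p)\bigr).$$
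We write $\operatorname{cost}(\Lambda)$ for the sum of the costs of all cuts.

**Proposition 2.1.** If $\Lambda$ is a layering of $S_0$, then
$$\alpha(P)\le 5\operatorname{cost}(\Lambda)+n\,(r(\Lambda)+4).$$

*Proof.* Restore the removed ends by lengthening the terminal pieces. The pieces now meet at the cuts and at the vertices of $P$; call both kinds of point *junctions*. The *word of a junction* $p$ between $\sigma_i$ and $\sigma_j$ is the word of $(\sigma_i,\dots,\sigma_j)$ at $\pi(p)$. Restoring the ends inserts at most two letters into any word, so it adds at most four runs.

Slide the cuts slightly along their edges so that all junctions have distinct $x$-coordinates. This can only delete letters from the words of junctions. Indeed, the pieces are closed, and no third piece projects onto the projection of a junction.

Replace $\sigma_i$ by the horizontal segment $\pi(\sigma_i)\times\{i\}$. At each junction, join the two pieces by a vertical segment, which we call a *post*. The resulting link $P'$ has the same diagram as $P$ under $\pi$, so it is isotopic to $P$.

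Now view $P'$ along the $y$-axis. The pieces appear as horizontal segments at distinct heights, and the posts as vertical segments with distinct abscissae. The word of a junction records, from bottom to top, on which side of its post the crossing pieces pass.

Divide each post into one interval for each run of its word, using one interval if the word is empty. Make all the divisions at distinct non-integer heights. The total number of intervals is at most $5\operatorname{cost}(\Lambda)+n(r(\Lambda)+4)$.

For an interval $V$, let $x_V$ be its abscissa. Put $\epsilon_V=-1$ if its run consists of plus signs, and $\epsilon_V=1$ otherwise. Build a link $P''$ by placing each $V$, at its original heights, on the vertical line over $(x_V,\epsilon_V)$. At each height where an interval ends, exactly two intervals end. Join their endpoints by two horizontal segments that meet on the $z$-axis.

The interior of each joining path lies in the open strip $|y|<1$ at its height, and this strip meets nothing else. Deform each path within its strip to be monotone in $x$. The link then has the same diagram along the $y$-axis as $P'$. So $P''$ is isotopic to $P$.

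Each interval, together with its two horizontal segments, is an arc in a half-plane bounded by the $z$-axis. Two arcs share a half-plane only if they come from the same post. In that case their height ranges are disjoint, and a small rotation puts them in different half-planes. This gives an arc presentation with one arc for each interval. ∎

We also need a standard planar fact [GY].

**Lemma 2.2.** Finitely many pairwise disjoint closed segments in the plane, none parallel to the $y$-axis, can be ordered so that every line $x=x_0$ meets them in order of increasing $y$.

*Proof.* It suffices to find a segment with nothing under it, list it first, and use induction. Call a left endpoint *exposed* if no segment passes under it. The lowest of the leftmost endpoints is exposed. Let $\sigma$ be the segment whose left endpoint is the rightmost exposed one.

Suppose that something lies under $\sigma$, and let $x_1$ be the least abscissa where this happens. Then $x_1$ is to the right of the left endpoint of $\sigma$. By minimality, the lowest segment at $x_1$ begins there. Its left endpoint is exposed, a contradiction. ∎

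## 3. Constructing a cheap layering

We use the following case of Guth's theorem.

**Polynomial partitioning** [Gu]. There is an absolute constant $C_0\ge1$ with the following property. For any $m$ lines in $\mathbb R^3$ and any $D\ge1$, there is a nonzero polynomial $f$ of degree at most $D$ such that each component of $\{f\ne0\}$ meets at most $C_0m/D^2$ of the lines.

We call these components the *cells* of $f$. There are $O(D^3)$ cells, by the Milnor–Thom bound [BPR]. All implied constants in this section are absolute.

Fix an integer $D$ with $\rho:=D^2/C_0>1$. Perturb $P$ so that its edges span distinct lines. For every nonempty set $S$ of edges, choose a partitioning polynomial $f_S$ for their lines. It is nonconstant because $\rho>1$.

There are finitely many of these polynomials. After a generic rotation of coordinates, $P$ is in general position and each $f_S$ has a nonzero coefficient of $z^{\deg f_S}$. Now shorten the edges as in Section 2, and identify them with the elements of $S_0$.

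### Prisms

Fix a nonempty $S\subseteq S_0$ and write $f=f_S$. For a cell $O$, let $S_O$ be the set of segments of $S$ that meet $O$. Then $|S_O|\le|S|/\rho$.

The polynomial $f$ does not vanish identically on any vertical segment. So we can choose $\varepsilon>0$ such that $|f|>2\varepsilon$ somewhere on each vertical segment joining two crossing points.

We take the cylindrical decomposition of $f^2-\varepsilon^2$ (see [BPR, Ch. 5]). Explicitly, let $g$ be its square-free part, and let $R(x,y)$ be the resultant of $g$ and $\partial g/\partial z$ with respect to $z$. Then $R\neq0$ and $\deg R\le4D^2$.

Let $X$ be the set of real zeros of the leading coefficient and of the discriminant, with respect to $y$, of the square-free part of $R$. Then $|X|=O(D^4)$. Over each interval $(a,b)$ of $\mathbb R\setminus X$, the curve $R=0$ consists of at most $4D^2$ disjoint graphs of continuous semialgebraic functions. These divide the plane into $O(D^6)$ open *bases*
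$$\tau=\{a<x<b,\ \phi_1(x)<y<\phi_2(x)\},$$
where infinite bounds are allowed.

The leading coefficient of $g$ in $z$ is constant. So over each base the surface $g=0$ consists of at most $2D$ disjoint continuous graphs. They divide $\tau\times\mathbb R$ into at most $2D+1$ open *prisms*.

There are $O(D^7)$ prisms in all. The complement $\Sigma$ of their union is the zero set of a polynomial of degree $O(D^4)$. Call a prism *thin* if $|f|<\varepsilon$ on it and *thick* if $|f|>\varepsilon$ on it. A thick prism is connected, so it lies in a single cell, to which we *assign* it.

Now translate the whole decomposition by a short generic vector $v$, keeping these labels and assignments. Choose $v$ so that:

- $\Sigma$ contains no crossing point and no endpoint of a segment of $S_0$;
- $f$ varies by less than $\varepsilon$ on every closed ball of radius $|v|$ centred in the convex hull of $P$.

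The translated decomposition has three properties.

**(a)** Each segment meets $\Sigma$ in $O(D^4)$ points. This holds because no segment is contained in $\Sigma$.

**(b)** If a segment of $S$ meets a thick prism assigned to $O$, then it belongs to $S_O$. Indeed, let $p$ be a common point. Then $p-v\in O$ and $|f(p-v)|>\varepsilon$. So $f$ has no zero between $p-v$ and $p$, and $p\in O$.

**(c)** No thin prism contains both crossing points over a double point. Otherwise it would contain the vertical segment joining them, and $|f|<2\varepsilon$ would hold on all of that segment.

### The recursion

**Lemma 3.1.** There is an absolute constant $C_1$ with the following property. Suppose that each $S_O$ has a layering $\Lambda_O$ of width at most $r$ and cost at most $T$, where $r\ge2$. Then $S$ has a layering of width at most
$$r'=6Dr+C_1D^7$$
and of cost at most
$$C_1D^3\,T+C_1D^4|S|\,(1+r').$$

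*Proof.* Cut the segments of $S$ at all their points in $\Sigma$; call these the *new cuts*. Inside each thick prism assigned to $O$, also make those cuts of $\Lambda_O$ that lie in the prism. No cut is a crossing point. The interior of each piece lies in one prism. We order the pieces belonging to a prism $Q$ into a *block*, as follows.

Suppose $Q$ is thick and assigned to $O$. By (b), each of its pieces is contained in a unique piece of $\Lambda_O$. Use the order inherited from $\Lambda_O$, breaking ties arbitrarily. Every word of this block arises from a word of $\Lambda_O$ by deleting and repeating letters. So it has at most $r$ runs.

Suppose $Q$ is thin. By (c), the connected components of the union of its pieces are segments with disjoint projections. Order them by Lemma 2.2, and list the pieces of each component consecutively. Every word of this block has at most two runs.

Order the bases arbitrarily. For each base in turn, list the blocks of its prisms from bottom to top. This is a layering. Indeed, the two crossing points over a double point lie over the same base. If they lie in different prisms, their pieces are correctly ordered. If they lie in the same prism, it is thick by (c), and the inherited order is correct.

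*Width.* Fix $q=(x_0,y_0)$. The functions $\phi_1,\phi_2$ bounding a base are semialgebraic. They therefore extend continuously to the finite endpoints of $(a,b)$, with values in $[-\infty,\infty]$. If the word of a block over this base contains both signs, then
$$a\le x_0\le b\qquad\text{and}\qquad\phi_1(x_0)<y_0<\phi_2(x_0).$$
At most two intervals $(a,b)$ satisfy the first condition. Over each of them, at most one base satisfies the second. Hence at most $2(2D+1)\le6D$ blocks contain both signs, and each contributes at most $r$ runs. Each of the other $O(D^7)$ blocks contributes at most one run.

*Cost.* By (a), there are $O(D^4|S|)$ new cuts, each of cost at most $1+r'$.

Every other cut lies inside a thick prism and is inherited from some $\Lambda_O$. Its two pieces lie in the same block, so all the pieces listed between them lie in that block too. Its cost is therefore at most its cost in $\Lambda_O$. The prisms are disjoint, so each cut of $\Lambda_O$ is inherited at most once. Summing over the $O(D^3)$ cells gives the bound. ∎

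It is essential that $T$ is multiplied by the number of cells and not by the much larger number of prisms.

**Proof of Theorem A for $\alpha$ and $\beta$.** Put $A=6+3C_1$. We claim that every $S\subseteq S_0$ with $|S|\le\rho^j$ has a layering with
$$r(\Lambda)\le A^{j+1}D^{j+7},\qquad \operatorname{cost}(\Lambda)\le A^{2j+2}D^{3j+11}.$$
For $j=0$ there is at most one segment, and no cut is needed. For $j\ge1$, Lemma 3.1 and induction give width at most
$$6A^jD^{j+7}+C_1D^7\le A^{j+1}D^{j+7}.$$
Since $|S|\le D^{2j}$, they give cost at most
$$C_1A^{2j}D^{3j+11}+2C_1A^{j+1}D^{3j+11}\le A^{2j+2}D^{3j+11}.$$
This proves the claim.

Let $J=\lceil\log n/\log\rho\rceil$. Then $n\le\rho^J\le D^{2J}\le C_0^JD^2n$. Proposition 2.1 gives
$$\alpha(P)\le 10A^{2J+2}D^{3J+11}\le 10A^{2J+2}C_0^{3J/2}D^{14}\,n^{3/2}.$$
Choose $D=\lceil\sqrt{C_0}\,e^{\sqrt{\log n}}\rceil$. Then $J\le\frac12\sqrt{\log n}+1$, so the factor in front of $n^{3/2}$ is $e^{O(\sqrt{\log n})}$. The bound on $\beta$ follows from $\beta\le\alpha/2$. ∎

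## 4. Triangulations and volume

The next proposition completes the proof of Theorem A. A volume bound of the same order for petal diagrams is due to Adams and Kehne [AK].

**Proposition 4.1.** $t(L)=O(\alpha\log\alpha)$, where $\alpha=\alpha(L)$.

*Proof.* Take a grid diagram with columns at $x=\frac12,\frac32,\dots,\alpha-\frac12$ and rows at $y=1,\dots,\alpha$. Put $h=\lceil\log_2\alpha\rceil$ and
$$\Omega=[0,2^h]\times[0,\alpha+1]\times[0,h+1].$$
Realize $L$ with the row segments on the bottom of $\Omega$, the column segments on the top, and a vertical pillar over each of the $2\alpha$ corners.

For $0\le l\le h$, divide the layer $l\le z\le l+1$ into $2^l$ strips by the planes $x\in2^{h-l}\mathbb Z$. For each pillar, cut the strip containing it by the wall $y=\text{const}$ through the pillar. This divides $\Omega$ into boxes.

Subdivide the faces of the boxes along their intersections with neighbouring boxes and along $L$. The row segments already lie in edges of boxes. The pillars cross walls from bottom to top. Each column segment crosses the top face of one box from side to side. We obtain a regular cell decomposition with axis-parallel edges that contains $L$ in its 1-skeleton.

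Every vertex lies in one of the $h+2$ planes $z\in\mathbb Z$. Each such plane contains $O(\alpha)$ strip boundaries and $O(\alpha)$ traces of walls from the adjacent layers. Each trace meets at most three of the strip boundaries. So there are $O(\alpha\log\alpha)$ vertices in total.

Since the edges are axis-parallel, each vertex belongs to a bounded number of cells. The barycentric subdivision therefore has $O(\alpha\log\alpha)$ tetrahedra. Cone off $\partial\Omega$ to triangulate $S^3$. After two more barycentric subdivisions, the exterior of $L$ is a subcomplex. ∎

**Proof of Theorem B(2).** In $T^3=(\mathbb R/\mathbb Z)^3$, consider the three *standard rods*
$$\{(\ast,\tfrac12,0)\},\qquad\{(\tfrac12,\ast,\tfrac12)\},\qquad\{(0,0,\ast)\}.$$
Their complement $M$ is homeomorphic to the complement of the Borromean rings [HP, §2]. It is hyperbolic; let $V$ be its volume.

The preimage $M_k$ of $M$ in $(\mathbb R/k\mathbb Z)^3$ has volume $k^3V$. It is the complement of $3k^2$ axis-parallel rods whose constant coordinates lie in $\frac12\mathbb Z$.

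Choose a PL homeomorphism $\mathbb R/k\mathbb Z\to\mathbb R/\mathbb Z$ that sends $0$ to $0$, sends $\frac12$ to $\frac12$, and sends all other multiples of $\frac12$ into $[\frac23,\frac56]$. Apply it in each coordinate. Three of the rods become the standard rods. The others become axis-parallel rods at distance at least $\frac16$ from the standard rods and from the point $o=(\frac14,\frac14,\frac14)$.

Remove from $T^3$ fixed thin polyhedral neighbourhoods of the standard rods and of $o$. Fix a PL embedding of the remainder in $\mathbb R^3$ whose image is the exterior of a polygonal copy of the Borromean rings, minus a ball about infinity. This embedding does not depend on $k$, and it is linear on the simplices of a finite triangulation. So it takes each remaining rod to a polygon with $O(1)$ edges.

Together with the Borromean rings, these polygons form a link with $O(k^2)$ sticks. Its complement is $M_k$, of volume $k^3V$. Taking $k$ to be a small constant multiple of $\sqrt n$ proves the claim. ∎

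## 5. Knots with few sticks and large braid index

### Tools

Normalize the HOMFLYPT polynomial by $v^{-1}P_{L_+}-vP_{L_-}=zP_{L_0}$. Let $d(L)$ be the least exponent of $v$ in $P_L$. If a knot $K$ is the closure of a $b$-strand braid of writhe $w$, then
$$w-b+1\le d(K),\qquad -w-b+1\le2g_4(K).$$
The first inequality is due to Morton and Franks–Williams [Mo, FW]. The second is Rudolph's slice-Bennequin inequality [Rud] for the mirror image, where $g_4$ is the smooth four-ball genus. Adding them gives
$$\beta(K)\ \ge\ 1-\tfrac12d(K)-g_4(K).\tag{1}$$

We draw fronts of Legendrian links in the $(\theta,u)$-plane. The Thurston–Bennequin number $tb$ of an oriented front is its writhe minus its number of left cusps. A crossing is positive exactly when both strands point in the same horizontal direction.

By a *ruling* we mean a pairing of the strands over each generic value of $\theta$ such that:

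- the two strands at a cusp are paired;
- paired strands never cross;
- the pairing follows the strands, except at certain crossings, called *switches*, where the two crossing strands exchange partners;
- at a switch, both crossing strands point to the right and lie above their partners, and just before the switch the higher strand has the lower partner.

This is a special case of an oriented normal ruling. Rutherford [Rut, §4] proved that if an oriented Legendrian link $L$ has an oriented normal ruling, then
$$d(L)=tb(L)+1.\tag{2}$$

### Fronts that give polygons

Put $e(\theta)=(\cos\theta,\sin\theta)$. The classical hodograph map
$$(p,\theta)\longmapsto(\theta,m,u)=\bigl(\theta,\ p\cdot e'(\theta),\ p\cdot e(\theta)\bigr)$$
is a diffeomorphism from $\mathbb R^2\times\mathbb R$ to $\mathbb R^3$ with the contact form $du-m\,d\theta$. Under it, the vertical line over $p$ is Legendrian. Its front is the *sinusoid of $p$*, the graph $u=p\cdot e(\theta)$. Two points whose $\theta$-coordinates differ by a number in $(0,\pi)$ are joined by a unique sinusoidal arc.

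Suppose that arcs of the sinusoids of $p$ and $p'$ meet at a corner over $\theta$. Their lifts are joined by the horizontal Legendrian segment $[p,p']\times\{\theta\}$, which projects to the corner. Thus a closed front made of $a$ sinusoidal arcs lifts to a polygon with $2a$ edges in $(p,\theta)$-space.

Suppose this polygon is embedded. Round the corners of the front, making a cusp wherever the horizontal direction reverses. This replaces each horizontal segment by a nearby arc that is monotone in $m$. So it gives a smooth Legendrian link of the same link type. Further $C^1$-small perturbations of the front also preserve the link type.

An *eye* is a front made of two graphs over the same interval that meet only at their endpoints.

### The link

Fix $k\ge2$, and put $N=3k$ and $\Theta=2\pi N$. Call the points of $\{0,\dots,k\}^2$ *black*, and the centres of the $k^2$ unit squares *white*. We denote a point and its sinusoid by the same letter. Black sinusoids are oriented to the right. All these sinusoids satisfy $|u|\le\sqrt2\,k$.

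The link has four kinds of component.

**Rectangles.** For each white point $w$, put $b=w+(\frac12,\frac12)$. Take the sinusoids $w$ and $b$ over $I=[-\frac\pi4,\Theta+\frac{3\pi}4]$. They agree at both ends of $I$, and they lift to the boundary of the rectangle $[w,b]\times I$.

These rectangles are disjoint, so their boundaries form an unlink $U$. The front of each component has $2N$ crossings, all negative, and one left cusp. Hence
$$tb(U)=-k^2(2N+1).\tag{3}$$

**Large eyes.** The $2k+1$ black points with a zero coordinate have not been used. For each such point $b$, form an eye whose upper strand is the sinusoid $b$ over an interval slightly larger than $I$.

Its lower strand, called a *deep strand*, consists of $O(N)$ sinusoidal arcs, each of $\theta$-length less than $\pi/4$. Place its interior corners below $u=-2k$, and choose all corners in general position. The deep strand then lies below $b$. Since a negative sinusoidal arc is convex, it also lies below $u=-2k$ over $[0,\Theta+\frac\pi2]$.

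**Small eyes.** Call the $4N$ values $\frac\pi2,\pi,\dots,\Theta$ *critical*. At a critical value $\theta_0$, the level sets of $p\cdot e(\theta_0)$ divide the black points into $k+1$ *rows*. They divide the white points into $k$ rows lying between these. The sinusoids of one row pass through a common point $(\theta_0,u_0)$.

For each black row except the lowest, add the eye made of three sinusoidal arcs with corners
$$(\theta_0-\eta,\ u_0-\tfrac14),\qquad(\theta_0,\ u_0+\tfrac14),\qquad(\theta_0+\eta,\ u_0-\tfrac14).$$
Orient its upper strand to the right. For sufficiently small $\eta$, the upper strand crosses each sinusoid of the row once before $\theta_0$ and once after. The eye meets no other strand constructed so far.

**Reversed copies.** Let $E$ be the union of the lifts of the large and small eyes. It has
$$\nu=2k+1+4Nk$$
components. Let $E'$ be a translate of $E$ by a short generic horizontal vector, with reversed orientation. Translation adds one fixed sinusoid to every strand, so the components of $E'$ are also eyes.

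Put $L=U\cup E\cup E'$. This is an embedded polygonal link with $O(k^2)$ edges and $k^2+2\nu$ components.

Corresponding components $E_i$ and $E_i'$ bound a thin oriented annulus. These annuli are disjoint from one another and from $U$. So $E_i\cup E_i'$ has linking number zero with every other component. Bennequin's inequality $tb\le-\chi$ [Be] gives $tb(E_i\cup E_i')\le0$. With (3), we get
$$tb(L)=tb(U)+\sum_i tb(E_i\cup E_i')\le-k^2(2N+1).\tag{4}$$

**Lemma 5.1.** After rounding and a suitable small perturbation, the front of $L$ has a ruling.

*Proof.* Pair the two strands of each component of $E'$ with each other throughout. They take part in no switch, and we ignore them from now on.

Between critical values, away from the small eyes, we maintain the following rule.

> Each white point is paired with the corner of its unit square whose sinusoid is highest. The remaining $2k+1$ black points are paired with the deep strands.

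To the left of the first small eyes, pair the two strands of each component with each other. For $\theta>0$ this obeys the rule.

*Passing a critical value $\theta_0$.* The points of the lowest black row are paired with deep strands, and they keep their partners.

Consider any other black row. List its points as $b_0,\dots,b_k$ in order of increasing height just before $\theta_0$. List the white row immediately below it as $w_1,\dots,w_k$ in the same way. The two upper corners of the square of $w_i$ are $b_{i-1}$ and $b_i$. Both orders reverse at $\theta_0$. So the rule requires the change of pairs
$$(b_0,F),\ (b_i,w_i)\quad\longrightarrow\quad(b_k,F),\ (b_{i-1},w_i)\qquad(1\le i\le k),$$
where $F$ is a deep strand.

Let $a$ and $\ell$ be the upper and lower strands of the small eye of this row. They are paired at its left cusp. Throughout the passage, $\ell$ lies below every $b_i$ and above every $w_i$, and $F$ lies below all of them.

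Resolve the multiple points by lowering $b_0$ very slightly near $\theta_0$, shifting the white multiple point a little to the right, and perturbing generically. We can do this so that the following events occur in the order listed. The only switches are those specified.

1. The strand $a$ rises through $b_0,\dots,b_k$. Switch at its first crossing, the one with $b_0$. This is allowed because the higher strand $b_0$ has partner $F$, which lies below $\ell$. The pairs become $(a,F)$ and $(b_0,\ell)$.

2. The strands $b_1,\dots,b_k$ reverse their order.

3. The strand $b_0$ rises through $b_k,b_{k-1},\dots,b_1$. Switch at each of these crossings. Write $w_{k+1}=\ell$. When $b_0$ reaches $b_i$, its partner is $w_{i+1}$, and the higher strand $b_i$ has the lower partner $w_i$. So the switch is allowed. At the end we have the pairs $(b_k,\ell)$ and $(b_{i-1},w_i)$ for $1\le i\le k$.

4. The strands $w_1,\dots,w_k$ reverse their order.

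5. The strand $a$ descends through $b_0,\dots,b_k$. Switch at its last crossing, the one with $b_k$. This is allowed because the higher strand $a$ has partner $F$, which lies below $\ell$. The pairs become $(b_k,F)$ and $(a,\ell)$.

Thus $a$ and $\ell$ are paired at their right cusp, and the rule is restored.

*Closing up.* The four critical values in one period move the partners of deep strands as follows, in this order:
$$\begin{aligned}(0,j)&\to(k,j)\quad(j>0),&\qquad (i,0)&\to(i,k)\quad(i<k),\\ (k,j)&\to(0,j)\quad(j<k),&\qquad (i,k)&\to(i,0)\quad(i>0).\end{aligned}$$
At each step all other partners stay fixed. On the black points with a zero coordinate, the composite is the 3-cycle
$$(0,0)\to(0,k)\to(k,0)\to(0,0).$$
Since $3\mid N$, after the last small eyes the two strands of each component are again paired with each other. They stay paired, without crossing, up to their right cusp. ∎

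**Proof of Theorem B(1).** By (2), (4) and Lemma 5.1,
$$d(L)\le1-k^2(2N+1).$$

We now turn $L$ into a knot. Let $L_0$ be an oriented polygonal link with at least two components. Join two components by a generic two-edge path whose interior misses the link. Along this path, take two orientation-compatible band sums that differ by one full twist. Each can be made with $O(1)$ additional sticks.

These two links form a skein triple $(L_+,L_-,L_0)$ with $L_0$, because the oriented smoothing of a crossing of the band cuts the band. By the skein relation, at least one of them satisfies $d(L_\pm)\le d(L_0)+1$.

Apply this step $k^2+2\nu-1$ times, starting from $L$. We obtain a knot $K$ with $O(k^2)$ sticks and
$$d(K)\le-2k^2N+2\nu.$$

To bound $g_4(K)$, build a surface in the four-ball in three stages. First undo the bands, returning to $L$. Then cap $E\cup E'$ with its $\nu$ annuli, which miss $U$. Finally, deeper in the ball, cap the unlink $U$ with $k^2$ discs. The result is a connected oriented embedded surface with Euler characteristic
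$$k^2-(k^2+2\nu-1)=1-2\nu.$$
So $g_4(K)\le\nu$, and (1) gives
$$\beta(K)\ge k^2N-2\nu+1=3k^3-24k^2-4k-1.$$
Taking $k$ to be a small constant multiple of $\sqrt n$ completes the proof. ∎

## 6. The spiral index

**Proof of Theorem D.** *Upper bound.* Take a spiral diagram with $m=sp(K)$ maxima, oriented so that its curvature is nonnegative. Choose the $y$-direction generically, so that the extrema are nondegenerate and are not crossings.

The extrema divide the diagram into $m$ ascending arcs $x=f_i(y)$ and $m$ descending arcs $x=g_j(y)$. By the sign of the curvature, each $f_i$ is concave and each $g_j$ is convex. So $f_i-g_j$ is concave on their common interval of definition. Its zeros are isolated, so it has at most two.

The extrema account for $2m$ of these zeros. Hence there are at most $2m^2-2m$ crossings between an ascending arc and a descending arc.

Smooth all crossings according to the orientation. A crossing between two ascending arcs, or between two descending arcs, creates no extremum. Every other crossing creates one maximum and one minimum. Each Seifert circle has a maximum, so there are at most
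$$m+(2m^2-2m)=2m^2-m$$
Seifert circles. By Yamada's theorem [Ya], $\beta(K)\le2m^2-m$.

*Examples.* Take a closed plane polygon with $O(m)$ edges that runs back and forth along $m$ horizontal lines, then back and forth along $m$ vertical lines, and makes all its connections outside the resulting grid. The coherently oriented squares of the grid form one colour class of a checkerboard. So the polygon has at least $\lfloor(m-1)^2/2\rfloor$ Seifert circles.

Bend each edge slightly to the left, round each left turn, and replace each right turn by a small left-turning loop. This gives a smooth generic closed curve $\gamma$ with positive curvature and rotation number $O(m)$. The Seifert circles inside the grid are still present.

Let $\mathbf n$ be the unit normal of $\gamma$. Choose a smooth function $\varphi$ of the parameter that changes sign after one circuit of $\gamma$. Require its zeros to be simple and to avoid the crossings, with at least two zeros between consecutive crossings.

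For small $\delta>0$, the curve $\gamma+\delta\varphi\mathbf n$ closes up after two circuits and has positive curvature. Make its crossings alternate. We obtain a diagram of a knot $K$ with $sp(K)=O(m)$.

Each Seifert circle of $\gamma$ gives two parallel Seifert circles. These share at least two crossings, coming from zeros of $\varphi$. Each crossing of $\gamma$ becomes four crossings, with the shadow of the braid $\sigma_2\sigma_1\sigma_3\sigma_2$. The two outer crossings join parallel circles, and the two middle crossings join the same pair of circles. Thus no two Seifert circles share exactly one crossing. In particular, the diagram has no nugatory crossing.

Diao, Hetyei and Liu [DHL] proved that for a reduced alternating diagram with this property, the braid index equals the number of Seifert circles. Therefore
$$\beta(K)\ge2\lfloor(m-1)^2/2\rfloor\ge m(m-2).\qquad∎$$
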